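\documentclass[reqno]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}

\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\Hyp}{\mathbf{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\Or}{\mathrm{O}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\ch}{\mathrm{ch}}
\newcommand{\sch}{\mathrm{sch}}
\newcommand{\sign}{\mathrm{sign}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\scpr}[1]{\langle #1 \rangle}

\title{Twisted signatures and pseudo-hyperbolic space forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

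\begin{document}

\begin{abstract}
The pseudo-hyperbolic space $\Hyp^{p,q}$, $p,q\geq 1$, has compact quotients when $(p,q)$ is $(2n,1)$, $(4n,3)$ or $(8,7)$. Kobayashi's space form conjecture predicts that this list is complete. We settle the open case of lowest dimension by showing that $\Hyp^{4,2}$ has no compact quotient. Together with earlier work, this proves the conjecture in all dimensions up to $9$.

The obstruction is the index of a signature operator twisted by a flat bundle with an indefinite form. A compact quotient would produce an aspherical $4$-manifold on which this index is too large for the twisted cohomology.

A second argument compares two measures on the boundary of the fundamental group. It gives another proof for $\Hyp^{4,2}$ and also excludes $\Hyp^{8,6}$.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

For $p,q\geq 1$, let $\bR^{p,q+1}$ be a real vector space with a nondegenerate symmetric bilinear form having $p$ positive and $q+1$ negative squares. The quadric
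\[
\Hyp^{p,q}:=\{v\in\bR^{p,q+1} \mid \scpr{v,v}=-1\}\cong \bR^p\times S^q
\]
is a pseudo-Riemannian manifold of signature $(p,q)$ and constant curvature $-1$. We say that it \emph{has a compact quotient} if some discrete subgroup of $\Or(p,q+1)$ acts on it properly discontinuously and cocompactly. For $q\geq 2$, this is equivalent to the existence of a closed, geodesically complete manifold of signature $(p,q)$ and curvature $-1$ \cite[Chapter 2]{Wolf}.

Compact quotients exist for
\begin{equation}\label{eqn:list}
(p,q)=(2n,1),\quad (4n,3),\quad (8,7),
\end{equation}
by work of Kulkarni and Kobayashi; see \cite{Kulkarni,KY}. Kobayashi's \emph{space form conjecture} \cite{Kobayashi,KY} asserts that there are no other cases.

Several necessary conditions are known. One needs $p>q$ \cite{CM,Wolf}, the product $pq$ must be even \cite{Kulkarni}, and in fact $p$ must be even \cite{Tholozan,Morita}. The strongest result known to us is due to Kassel, Morita and Tholozan \cite{KMT}: if $\Hyp^{p,q}$ has a compact quotient, then
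\begin{equation}\label{eqn:KMT}
2^{\phi(q)} \text{ divides } p,\qquad \phi(q):=\#\{1\leq s\leq q \mid s\equiv 0,1,2,4 \bmod 8\}.
\end{equation}
This is exactly the condition under which the linearized (``tangential'') version of the problem has a solution \cite{KY}. Any further obstruction must therefore distinguish $\Hyp^{p,q}$ from its linearization. The pair of lowest dimension which satisfies \eqref{eqn:KMT} but is not in \eqref{eqn:list} is $(4,2)$. Our main result disposes of this pair and of one more.

\begin{thm}\label{thm:main}
\mbox{}
\begin{enumerate}
\item The space $\Hyp^{4,2}$ has no compact quotient.
\item The space $\Hyp^{8,6}$ has no compact quotient.
\end{enumerate}
\end{thm}

Going through the solutions of \eqref{eqn:KMT}, we obtain the following.

\begin{cor}
The space form conjecture holds if $p+q\leq 9$, if $p\leq 7$, and if $p\leq q+2$.
\end{cor}

We do not prove the whole conjecture; the first remaining case is $\Hyp^{8,2}$.

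Two more general results lie behind Theorem \ref{thm:main}. The first is an inequality in the spirit of Milnor's \cite{Milnor}. We write $b_j^{(2)}(N)$ for the $L^2$-Betti numbers of the universal cover of $N$.

\begin{thm}\label{thm:inequality}
Let $N$ be a closed connected oriented smooth $4$-manifold with residually finite fundamental group. Let $V\to N$ be a flat real vector bundle with a parallel nondegenerate symmetric form of signature $(r,s)$, and let $V_+\subset V$ be a maximal positive definite subbundle. Then
\[
\bigl|(r-s)\,\sign(N)+8\,p_1(V_+)[N]\bigr|\leq (r+s)\,b_2^{(2)}(N).
\]
\end{thm}

We prove this in \S\ref{sec:inequality}, using the idea on which Ebert's vanishing theorem for higher signature classes \cite{Ebert} rests. When the signature operator is twisted by a flat bundle with an indefinite form, its index detects the characteristic classes of $V_+$, while its kernel is still a cohomology group with local coefficients. Ebert concludes that the kernel has constant dimension in a family; we bound the kernel in a tower of finite covers.

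The operator is due to Lusztig \cite{Lusztig}, see also \cite{Atiyah,Meyer}, and Gromov \cite[\S 8]{Gromov} used it to bound Morse numbers from below. The estimate for twisted cohomology that we need is due to Boschheidgen and Jaikin-Zapirain \cite{BJ}. So Theorem \ref{thm:inequality} is a short consequence of known tools, and our contribution is its application.

That application is the subject of \S\ref{sec:42}. By a theorem of Kassel and Tholozan \cite{KT}, a cocompact group on $\Hyp^{4,2}$ is Anosov. We let it act in the spin representation $\bR^{4,4}$ of $\Spin(4,3)$, where a theorem of Seppi, Smith and Toulisse \cite{SST} makes it the fundamental group of a closed aspherical $4$-manifold $N$. Theorem \ref{thm:inequality} then reads
\[
\tfrac{25}{3}\,|\chi(N)|\leq 7\,b_2^{(2)}(N),
\]
and $\chi(N)\neq 0$. This contradicts the four-dimensional Singer conjecture, which is proved in the recent preprint \cite{Singer4}.

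The second general result contains Theorem \ref{thm:main} (2) as the case $k=7$.

\begin{thm}\label{thm:odd}
If $k\geq 3$ is odd, then $\Hyp^{k+1,k-1}$ has no compact quotient.
\end{thm}

The proof is given in \S\ref{sec:odd}. It shares only \S\ref{subsec:boundary} with the first argument, and it uses neither index theory nor \cite{SST,Singer4}. The case $k=3$ is thus a second proof of Theorem \ref{thm:main} (1), and Theorem \ref{thm:main} does not depend on those two papers.

\section{Proof of the signature inequality}\label{sec:inequality}

\subsection{The twisted signature operator}

Let $M$ be a closed oriented Riemannian $2m$-manifold. Let $(V,\nabla)$ be a flat complex vector bundle on $M$ with a parallel nondegenerate hermitian form $\eta$. Choose an $\eta$-orthogonal splitting $V=V_+\oplus V_-$ into a positive and a negative definite subbundle, and let $\sigma=\pm1$ on $V_\pm$. Then $\eta(\_,\sigma\_)$ is a bundle metric, which we use to define
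\[
D_V:=d_\nabla+d_\nabla^*
\]
on $V$-valued differential forms. Put $\sch(V):=\ch(V_+)-\ch(V_-)$, and let $\cL=1+\frac{1}{12}p_1+\dots$ be the multiplicative class of the power series $\frac{x/2}{\tanh(x/2)}$.

We need three facts, all of which can be found in \cite[\S\S 2.2--2.3]{Ebert}.
\begin{enumerate}
\item The operator $D_V$ is elliptic and anticommutes with $\tau\otimes\sigma$, where $\tau$ is the grading of the ordinary signature operator.
\item Its kernel is isomorphic to the twisted cohomology $H^*(M;V)$. Since $\tau\otimes\sigma$ exchanges the degrees $j$ and $2m-j$, only $H^m(M;V)$ contributes to the index.
\item Its index is $\pm 2^m(\cL(TM)\,\sch(V))[M]$.
\end{enumerate}
The characteristic number in (3) is multiplicative under finite covers. For every cover $M'\to M$ of finite degree $D$, we therefore have
\begin{equation}\label{eqn:indexbound}
\bigl|2^m(\cL(TM)\,\sch(V))[M]\bigr|\leq \frac{\dim H^m(M';V)}{D}.
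\end{equation}

\subsection{Twisted cohomology of finite covers}

The next lemma is a weak form of the main result of \cite{BJ}. We include a proof, which follows their method of reduction modulo large primes.

\begin{lem}\label{lem:covers}
Let $X$ be a finite connected simplicial complex with residually finite fundamental group, and let $V$ be a complex local system of rank $r$ on $X$. For each $j$ and each $\epsilon>0$, there is a cover $X'\to X$ of finite degree $D$ with
\[
\dim H^j(X';V)\leq rD\,(b_j^{(2)}(X)+\epsilon).
\]
\end{lem}

\begin{proof}
Let $n$ be the dimension of $X$ and $c$ its number of simplices. The holonomy of $V$ takes values in $\GL_r(R)$ for a finitely generated subring $R\subset\bC$. By the Nullstellensatz, $R$ admits a homomorphism to a number field. Hence for all but finitely many primes $\ell$, it admits a homomorphism to a finite field $\bF$ of characteristic $\ell$. Choose such a prime with
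\[
c\log(n+1)/\log\ell<\epsilon/2.
\]

Next choose a descending chain of normal subgroups of finite index in $\pi_1(X)$, with trivial intersection, all contained in the kernel of $\pi_1(X)\to\GL_r(\bF)$. By L\"uck's approximation theorem \cite{Lueck}, the rational Betti numbers of the associated covers, divided by the degree, converge to the $L^2$-Betti numbers of $X$. So one of these covers $X'$, of degree $D$, satisfies
\[
b_j(X';\bQ)\leq D\,(b_j^{(2)}(X)+\epsilon/2).
\]

The twisted cochain complex of $X'$ is given by matrices over $R$, whose ranks can only drop under $R\to\bF$. The reduced local system is trivial on $X'$, and hence
\[
\dim H^j(X';V)\leq r\,b_j(X';\bF_\ell).
\]

It remains to compare $\bF_\ell$ with $\bQ$. Suppose that an integral boundary matrix of $X'$ has rank $t$ over $\bQ$ and rank $t-s$ over $\bF_\ell$. By the Smith normal form, all its $t\times t$ minors are divisible by $\ell^s$. Its columns have length at most $\sqrt{n+1}$, so Hadamard's inequality, applied to a nonzero minor, gives $\ell^s\leq(n+1)^{t/2}$. As $t\leq cD$, we get $s\leq D\epsilon/4$. Two boundary matrices enter into $b_j$, so
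\[
b_j(X';\bF_\ell)\leq b_j(X';\bQ)+D\epsilon/2.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:inequality}]
Let $V_-:=V_+^\perp$. Since $V$ is flat, $p_1(V_+)+p_1(V_-)=0$ in rational cohomology. For a real bundle $E$ we have $\ch_2(E\otimes\bC)=p_1(E)$, so that
\[
\sch(V\otimes\bC)=(r-s)+2p_1(V_+).
\]
By the signature theorem,
\[
4\,(\cL(TN)\,\sch(V\otimes\bC))[N]=(r-s)\,\sign(N)+8\,p_1(V_+)[N].
\]
Now combine \eqref{eqn:indexbound} with Lemma \ref{lem:covers} and let $\epsilon\to0$.
\end{proof}

\section{The case of signature $(4,2)$}\label{sec:42}

\subsection{The boundary map of a compact quotient}\label{subsec:boundary}

In this subsection, $p>k\geq 2$ are arbitrary. Fix an orthogonal splitting $V=\bR^{p,k}=V_+\oplus V_-$ into definite subspaces, and let $|\cdot|$ be the associated euclidean norm. Let $G=\SO_0(p,k)$ be the identity component of $\Or(p,k)$, with maximal compact subgroup $K=\SO(V_+)\times\SO(V_-)$.

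Let $(u_i)$ and $(t_i)$ be orthonormal bases of $V_+$ and $V_-$. The vectors $(u_i+t_i)/\sqrt2$ for $i\leq k$, then $u_i$ for $i>k$, then $(u_i-t_i)/\sqrt2$ for $i\leq k$ define coordinates
\[
v=(\alpha,w,\beta)\in\bR^k\times\bR^{p-k}\times\bR^k,
\]
in which
\[
\scpr{v,v}=2\,\alpha\cdot\beta+|w|^2,\qquad |v|^2=|\alpha|^2+|w|^2+|\beta|^2.
\]
Each $g\in G$ has a Cartan decomposition
\begin{equation}\label{eqn:cartan}
g=\kappa a\kappa',\qquad \kappa,\kappa'\in K,\qquad a(\alpha,w,\beta)=(A\alpha,w,A^{-1}\beta),
\end{equation}
where $A=\mathrm{diag}(e^{\mu_1(g)},\dots,e^{\mu_k(g)})$ and $\mu_1(g)\geq\dots\geq\mu_k(g)\geq0$.

Suppose that a discrete group $\Gamma\subset\Or(p,k)$ acts properly discontinuously and cocompactly on $\Hyp^{p,k-1}$. Then $\Gamma$ is finitely generated; we denote word length by $|\gamma|$. By Selberg's lemma, we may pass to a subgroup of finite index and assume that $\Gamma$ is torsion-free and contained in $G$.

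The stabilizer of a point of $\Hyp^{p,k-1}$ corresponds to the wall $\mu_k=0$. So the sharpness theorem of Kassel and Tholozan takes the following form.

\begin{thm}[\cite{KT}]\label{thm:sharp}
There are $c,C>0$ such that $\mu_k(\gamma)\geq c|\gamma|-C$ for all $\gamma\in\Gamma$.
\end{thm}

We combine this with the characterization of Anosov representations by singular values $s_1\geq s_2\geq\dots$. If $s_j(g)>s_{j+1}(g)$, let $U_j(g)$ be the span of the $j$ longest axes of the image of the unit ball under $g$.

\begin{thm}[\cite{KLP,BPS,GGKW}]\label{thm:anosov}
Let $\Lambda\subset\Or(r,s)$ be finitely generated and let $j<(r+s)/2$. Assume that there are $c,C>0$ with
\[
\log(s_j(\gamma)/s_{j+1}(\gamma))\geq c|\gamma|-C
\]
for all $\gamma\in\Lambda$. Then $\Lambda$ is word hyperbolic and $j$-Anosov. In particular, there is a continuous equivariant map $\xi$ from $\partial\Lambda$ to the space of totally isotropic $j$-planes such that
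\begin{enumerate}
\item $\xi(x)\oplus\xi(y)^\perp=\bR^{r,s}$ whenever $x\neq y$;
\item $U_j(\gamma_i)\to\xi(x)$ whenever $\gamma_i\to x\in\partial\Lambda$.
\end{enumerate}
\end{thm}

Since $p>k$, we have $\log(s_k/s_{k+1})=\mu_k$ on $G$. Thus Theorem \ref{thm:anosov} applies to $\Gamma$ with $j=k$, and from now on $\xi$ denotes the resulting map. Each $\xi(x)$ is the graph of a linear map $\varphi_x:V_-\to V_+$ which preserves $|\cdot|$. The following lemma is familiar in this setting; compare \cite{KT}.

\begin{lem}\label{lem:partition}
Each nonzero null vector of $V$ lies in $\xi(x)$ for exactly one $x\in\partial\Gamma$. Moreover, $\partial\Gamma$ is homeomorphic to $S^{p-1}$.
\end{lem}

\begin{proof}
Uniqueness follows from Theorem \ref{thm:anosov} (1), since $\xi(y)\subset\xi(y)^\perp$.

For existence, let $v=v_++v_-$ with $v_\pm\in V_\pm$ and $|v_\pm|=1$. The points $v_i=iv_++\sqrt{i^2+1}\,v_-$, $i=1,2,\dots$, lie in $\Hyp^{p,k-1}$, and their directions converge to that of $v$. By cocompactness, $v_i=\gamma_ic_i$ with $c_i\in\Hyp^{p,k-1}$ and $|c_i|\leq R$. The $\gamma_i$ leave every finite set, so we may assume that $\gamma_i\to x\in\partial\Gamma$.

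Write $\gamma_i=\kappa_ia_i\kappa_i'$ as in \eqref{eqn:cartan}, and $\kappa_i'c_i=(\alpha_i,w_i,\beta_i)$. From $2\,\alpha_i\cdot\beta_i\leq-1$ we get $|\alpha_i|\geq 1/(2R)$. Hence $|A_i\alpha_i|\to\infty$, while $w_i$ and $A_i^{-1}\beta_i$ stay bounded. So the angle between $v_i$ and $U_k(\gamma_i)$ tends to zero, which shows $v\in\xi(x)$.

Finally, fix a unit vector $t\in V_-$. By what we have shown, the continuous map $x\mapsto\varphi_x(t)$ is a bijection from the compact space $\partial\Gamma$ onto the unit sphere of $V_+$.
\end{proof}

\subsection{Passage to a four-manifold}

Now let $(p,k)=(4,3)$. We recall the spin representation in terms of the quaternions $\bH$. Identify $V_+=\bH$ and $V_-=\mathrm{Im}\,\bH$. Let $W=W_1\oplus W_2=\bH\oplus\bH$, with the quadratic form $|w_1|^2-|w_2|^2$ of signature $(4,4)$. For $v=(x,y)\in V$, put
\[
c(v)(w_1,w_2):=(xw_2+w_1y,\ \bar xw_1-w_2y).
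\]
Then $c(v)^2=\scpr{v,v}$, and $c(v)$ is skew for the form on $W$. So the connected spin double cover $\tilde G$ of $G$ is realized as a subgroup of $\Or(4,4)$. The preimage $\tilde K$ of $K$ is the image of $\Sp(1)^3$, which acts on $V$ and $W$ by
\begin{equation}\label{eqn:compact}
(x,y)\mapsto(q_1x\bar q_2,\ q_3y\bar q_3),\qquad (w_1,w_2)\mapsto(q_1w_1\bar q_3,\ q_2w_2\bar q_3).
\end{equation}
A principal $\tilde G$-bundle reduces to $\tilde K$. It thus gives oriented vector bundles $V_\pm$, $W_1$ and $W_2$, which we denote by the same letters as the representations.

We shall use the following consequence of the solution of the asymptotic Plateau problem in pseudo-hyperbolic space.

\begin{thm}[\cite{SST}]\label{thm:SST}
Let $\Lambda\subset\Or(r,s)$ be a $1$-Anosov subgroup whose boundary is homeomorphic to $S^{r-1}$. Assume that the images of any three distinct boundary points span a subspace of signature $(2,1)$. Then $\Lambda$ acts properly discontinuously and cocompactly on a smooth spacelike submanifold of the space of negative lines in $\bR^{r,s}$ which is diffeomorphic to $\bR^r$.
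\end{thm}

\begin{prop}\label{prop:fourmanifold}
Suppose that $\Hyp^{4,2}$ has a compact quotient. Then there is a closed connected oriented aspherical smooth $4$-manifold $N$, together with a flat $\tilde G$-bundle, such that
\begin{enumerate}
\item $\pi_1(N)$ is residually finite;
\item for some ordering $\{i,j\}=\{1,2\}$, the bundle $W_i$ is isomorphic to $TN$ and $W_j$ has a nowhere vanishing section;
\item $\chi(N)\neq0$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\Gamma\subset G$ be as in \S\ref{subsec:boundary}. Its preimage in $\tilde G$ is a finitely generated linear group. It therefore has a torsion-free subgroup of finite index, which maps injectively to $G$. So we may assume that $\Gamma$ lifts to $\tilde G$.

The group $\tilde K$ acts on $W$ by euclidean isometries. By the usual description of the weights of the spin representation, the singular values of $\gamma\in\Gamma$ on $W$ are the eight numbers
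\[
\exp\tfrac12\bigl(\pm\mu_1(\gamma)\pm\mu_2(\gamma)\pm\mu_3(\gamma)\bigr).
\]
The ratio of the two largest is $e^{\mu_3(\gamma)}$. By Theorems \ref{thm:sharp} and \ref{thm:anosov}, $\Gamma$ is a $1$-Anosov subgroup of $\Or(4,4)$. By Lemma \ref{lem:partition}, its boundary is $S^3$.

Three distinct boundary points give three pairwise non-orthogonal null lines in $W$. Their Gram determinant is nonzero, so they span a subspace of signature $(2,1)$ or $(1,2)$. The space of distinct triples in $S^3$ is connected, and hence only one of the two signatures occurs. After possibly changing the sign of the form on $W$, it is $(2,1)$. Let $W_i$ be the summand that is now positive, and $W_j$ the other one.

Theorem \ref{thm:SST} provides an invariant spacelike submanifold $\Sigma\cong\bR^4$. As $\Gamma$ is torsion-free, $N:=\Gamma\backslash\Sigma$ is a closed aspherical manifold. The inclusion $\Gamma\subset\tilde G$ defines the flat bundle, and (1) holds by Malcev's theorem.

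The flat bundle $W\to N$ contains the tautological negative line bundle $L$. After passing to a double cover if necessary, $L$ is trivial. Then $TN$ is a positive definite subbundle of $W$ of rank $4$, and $L\subset TN^\perp$. The projections $TN\to W_i$ and $TN^\perp\to W_j$ are injective, and hence isomorphisms. This proves (2) and shows that $N$ is orientable.

For (3), consider the closed $6$-manifold $M=\Gamma\backslash\Hyp^{4,2}$. The homotopy fibre of $M\to B\Gamma\simeq N$ is $S^2$, so $\chi(M)=2\chi(N)$. On the other hand, $M$ has even dimension and constant nonzero curvature. By the Gauss--Bonnet formula for indefinite metrics \cite{Chern}, $\chi(M)$ is a nonzero multiple of the volume of $M$; see also \cite{Kulkarni}.
\end{proof}

\subsection{The characteristic numbers}

The last ingredient is the Singer conjecture in dimension four.

\begin{thm}[\cite{Singer4}]\label{thm:singer}
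If $N$ is a closed connected aspherical $4$-manifold, then $b_j^{(2)}(N)=0$ for $j\neq2$. Consequently, $b_2^{(2)}(N)=\chi(N)$.
\end{thm}

\begin{proof}[Proof of Theorem \ref{thm:main} (1)]
Assume that there is a compact quotient, and let $N$ be as in Proposition \ref{prop:fourmanifold}. Since $\Sp(1)^3\to\tilde K$ is a finite cover,
\[
H^*(B\tilde K;\bQ)=\bQ[z_1,z_2,z_3],\qquad z_l=x_l^2,
\]
where $\pm x_l$ are the weights of the standard representation of the $l$th factor. We use the same letters for the induced classes on $N$.

By \eqref{eqn:compact}, a maximal torus acts on $V_+$ with rotation numbers $x_1\pm x_2$, on $V_-$ with $2x_3$, and on $W_l$ with $x_l\pm x_3$. Hence
\begin{align*}
p_1(V_+)&=2z_1+2z_2, & p_1(V_-)&=4z_3,\\
p_1(W_l)&=2z_l+2z_3, & e(W_l)&=\pm(z_l-z_3)\qquad(l=1,2).
\end{align*}
The bundle $W_j$ has a nowhere vanishing section, so $z_j=z_3$. The bundle $V$ is flat, so $2z_1+2z_2+4z_3=0$, and therefore $z_i=-3z_3$. Using $TN\cong W_i$, we find
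\[
p_1(V_+)=p_1(TN)=-4z_3,\qquad e(TN)=\pm4z_3.
\]

Orient $N$ so that $p_1(TN)[N]=\chi(N)$. Then $\sign(N)=\frac13\chi(N)$ and $p_1(V_+)[N]=\chi(N)$. Theorem \ref{thm:inequality} with $(r,s)=(4,3)$ and Theorem \ref{thm:singer} yield
\[
\tfrac{25}{3}\,|\chi(N)|=\bigl|\tfrac13\chi(N)+8\chi(N)\bigr|\leq 7\,b_2^{(2)}(N)=7\chi(N).
\]
This forces $\chi(N)=0$, contrary to Proposition \ref{prop:fourmanifold} (3).
\end{proof}

\section{Nonexistence in signature $(k+1,k-1)$}\label{sec:odd}

We turn to Theorem \ref{thm:odd}. Let $k\geq3$ be odd, let $p=k+1$, and suppose that $\Gamma\subset G$ is as in \S\ref{subsec:boundary}. We construct two finite measures on $\partial\Gamma$, one from the null cone and one from the quadric
\[
Q:=\{u\in V\mid\scpr{u,u}=1\}.
\]
We then show that on small shadows the first is negligible compared to the second, which is impossible. Estimates of this kind go back to Sullivan's shadow lemma; see \cite{Coornaert} for hyperbolic groups and \cite{PSW} for Anosov representations.

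The second measure comes from a parity argument. The orientation convention involved is the one used for Margulis invariants in \cite{AMS}. Orient $V_+$ and $V_-$. A totally isotropic $k$-plane $\zeta$ is the graph of an isometric embedding $\varphi:V_-\to V_+$. Let $n_\zeta\in V_+$ be the unit normal to $\varphi(V_-)$ which completes the image of an oriented basis to an oriented basis. Then $\zeta^\perp=\zeta\oplus\bR n_\zeta$, so $Q\cap\zeta^\perp$ has the two components $\pm n_\zeta+\zeta$. Put
\[
Q_\zeta:=n_\zeta+\zeta,\qquad Q(O):=\bigcup_{x\in O}Q_{\xi(x)}\quad\text{for } O\subset\partial\Gamma.
\]

\begin{lem}\label{lem:parity}
\mbox{}
\begin{enumerate}
\item $gQ_\zeta=Q_{g\zeta}$ for all $g\in G$.
\item If $\zeta\cap\zeta'=0$, then $Q_\zeta\cap Q_{\zeta'}=\emptyset$.
\item The map $\partial\Gamma\times V_-\to Q$, $(x,t)\mapsto n_{\xi(x)}+\varphi_x(t)+t$, is an open embedding.
\end{enumerate}
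\end{lem}

\begin{proof}
(1) We have $gQ_\zeta=\pm Q_{g\zeta}$, where the sign is $\scpr{gn_\zeta,n_{g\zeta}}$. This is continuous in $g$, and $G$ is connected.

(2) Suppose that $u\in Q_\zeta\cap Q_{\zeta'}$. The group $G$ is transitive on $Q$, so by (1) we may assume that $u\in V_+$. Then $n_\zeta=u=n_{\zeta'}$. The embeddings $\varphi$ and $\varphi'$ therefore have the same oriented image, and $\varphi^{-1}\varphi'\in\SO(V_-)$. Since $k$ is odd, this rotation fixes a vector $t\neq0$. Hence $\varphi(t)+t$ is a nonzero vector in $\zeta\cap\zeta'$.

(3) The map is continuous, and it is injective by (2). By Lemma \ref{lem:partition}, its source is a manifold of dimension $2k=\dim Q$. Apply invariance of domain.
\end{proof}

Let $\vol$ be the $G$-invariant smooth measure on $Q$. By Lemma \ref{lem:parity} (3), the formula
\[
\nu(O):=\vol\{u\in Q(O)\mid |u|\leq2\}
\]
defines a finite Borel measure on $\partial\Gamma$. It is positive on nonempty open sets, because $|n_\zeta|=1$.

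Let $Z$ be the compact space of null vectors of euclidean norm $1$, with its $K$-invariant probability measure $dz$. Lemma \ref{lem:partition} defines a map $\pi:Z\to\partial\Gamma$ by the condition $z\in\xi(\pi(z))$. It has closed graph and is thus continuous. Let $\lambda$ be the probability measure $\pi_*(dz)$.

\begin{lem}\label{lem:comparison}
Let $\gamma_i\in\Gamma$ be a sequence with $\gamma_i^{-1}\to y\in\partial\Gamma$. Let $C\subset\partial\Gamma\setminus\{y\}$ be compact, and let $O\subset\partial\Gamma$ be open and nonempty. Then
\[
\lambda(\gamma_iC)/\nu(\gamma_iO)\to0.
\]
\end{lem}

\begin{proof}
Write $\gamma_i=\kappa_ia_i\kappa_i'$ as in \eqref{eqn:cartan}. It suffices to treat a subsequence of any given subsequence, so we may assume that $\kappa_i'\to\kappa'$. Theorem \ref{thm:anosov} (2), applied to $\gamma_i^{-1}$, shows that
\[
\kappa'\xi(y)=\{\alpha=0,\ w=0\},\qquad \kappa'\xi(y)^\perp=\{\alpha=0\}.
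\]
We shall find constants $c_1,c_2>0$ such that, for all large $i$,
\begin{equation}\label{eqn:estimates}
\lambda(\gamma_iC)\leq c_1\,\frac{e^{-(k-1)\mu_k(\gamma_i)}}{\det A_i},\qquad \nu(\gamma_iO)\geq\frac{c_2}{\det A_i}.
\end{equation}
This proves the lemma, since $k>1$ and $\mu_k(\gamma_i)\to\infty$.

\emph{The upper bound.} Dividing the Lebesgue measure of $V$ by the differential of the quadratic form gives a $G$-invariant measure on the null cone. It is homogeneous of degree $\dim V-2=2k-1$. Hence for $g\in G$ and a Borel set $E\subset Z$, the radial projection of $gE$ to $Z$ has measure
\[
\int_E|gz|^{-(2k-1)}\,dz.
\]

The compact set $\pi^{-1}(C)$ is disjoint from $\xi(y)^\perp$, by Theorem \ref{thm:anosov} (1). So there is $\epsilon>0$ such that $|\alpha|\geq\epsilon$ on $\kappa_i'\pi^{-1}(C)$ for all large $i$. It follows that
\[
\lambda(\gamma_iC)\leq\int_{Z\cap\{|\alpha|\geq\epsilon\}}|A_i\alpha|^{-(2k-1)}\,dz
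\leq\epsilon^{-(2k-1)}\int_{S^{k-1}}|A_i\theta|^{-(2k-1)}\,d\theta,
\]
where $d\theta$ is the round probability measure. For the second inequality, note that the subgroup $\SO(k)\subset K$ which rotates $\alpha$ and $\beta$ simultaneously preserves both $dz$ and the domain of integration. Thus $\alpha/|\alpha|$ is uniformly distributed on that domain.

Now $|A_i\theta|\geq e^{\mu_k(\gamma_i)}$. Moreover, computing the volume of $\{|A_i\alpha|\leq1\}$ in polar coordinates gives
\[
\int_{S^{k-1}}|A_i\theta|^{-k}\,d\theta=\frac1{\det A_i}.
\]
The first estimate in \eqref{eqn:estimates} follows.

\emph{The lower bound.} Pick $x\in O\setminus\{y\}$. Since $\xi(x)\oplus\xi(y)^\perp=V$, the affine space $Q_{\xi(x)}$ meets $\xi(y)^\perp$ in a point $u$. Then $\kappa'u=(0,w_0,\beta_0)$ with $w_0=\pm1$.

Near $\kappa'u$, we use $(\alpha,\beta)$ as coordinates on $Q$, with $w=w_0\sqrt{1-2\,\alpha\cdot\beta}$. In this chart, let
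\[
P:=\{|\alpha|\leq\delta,\ |\beta-\beta_0|\leq\delta\},\qquad
P_i:=\{|A_i\alpha|\leq\delta,\ |\beta-\beta_0|\leq\delta\}\subset P.
\]
The set $Q(O)$ is open by Lemma \ref{lem:parity} (3). So we can fix $\delta\in(0,1)$ such that $P$ lies in the chart, $w^2\leq2$ on $P$, and $(\kappa')^{-1}P\subset Q(O)$. As $P$ is compact, $(\kappa_i')^{-1}P\subset Q(O)$ for all large $i$. The density of $\vol$ is bounded below on $P$, and hence
\[
\vol(P_i)\geq c_2/\det A_i
\]
for some $c_2>0$. For large $i$, every $v\in P_i$ satisfies
\[
|a_iv|^2\leq\delta^2+2+e^{-2\mu_k(\gamma_i)}(|\beta_0|+\delta)^2\leq4.
\]
By Lemma \ref{lem:parity} (1), the set $\gamma_i(\kappa_i')^{-1}P_i=\kappa_ia_iP_i$ is therefore contained in
\[
\{u\in Q(\gamma_iO)\mid|u|\leq2\}.
\]
It has the same volume as $P_i$, which proves the second estimate in \eqref{eqn:estimates}.
\end{proof}

Fix a Cayley graph of $\Gamma$. The \emph{shadow} $S_R(\gamma)\subset\partial\Gamma$ is the closed set of endpoints of those geodesic rays from $1$ which meet the closed ball of radius $R$ about $\gamma$. We record two standard properties of shadows in a hyperbolic group.

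\begin{lem}\label{lem:shadows}
For sufficiently large $R$, the following hold.
\begin{enumerate}
\item For each $n$, the shadows $S_R(\gamma)$ with $|\gamma|=n$ cover $\partial\Gamma$, with multiplicity at most a constant $m_R$ independent of $n$.
\item Every sequence $\gamma_i$ with $|\gamma_i|\to\infty$ has a subsequence along which $\gamma_i^{-1}\to y\in\partial\Gamma$ and
\[
O\subset\gamma_i^{-1}S_R(\gamma_i)\subset C,
\]
for a fixed nonempty open set $O$ and a fixed compact set $C\subset\partial\Gamma\setminus\{y\}$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Let $x\in\partial\Gamma$, and fix a geodesic ray $r$ from $1$ to $x$. Then $x\in S_R(r(n))$. Conversely, any two rays from $1$ to $x$ are uniformly close. So if $x\in S_R(\gamma)$ and $|\gamma|=n$, the distance from $\gamma$ to $r(n)$ is bounded in terms of $R$ and the hyperbolicity constant.

(2) A point $x$ lies in $\gamma^{-1}S_R(\gamma)$ if and only if some ray from $\gamma^{-1}$ to $x$ passes within distance $R$ of $1$. Up to a uniform additive error, the distance from $1$ to such a ray is the Gromov product $(\gamma^{-1}\cdot x)_1$.

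Choose nonempty open sets $O_1,O_2\subset\partial\Gamma$ with disjoint closures, and disjoint open neighbourhoods $N_1,N_2$ of these closures in $\Gamma\cup\partial\Gamma$. The Gromov product of a point of $O_l$ and a point outside $N_l$ is uniformly bounded. Each $\gamma^{-1}$ lies outside $N_1$ or outside $N_2$. So for large $R$, each set $\gamma^{-1}S_R(\gamma)$ contains $O_1$ or $O_2$.

Pass to a subsequence for which this is always the same set $O$, and for which $\gamma_i^{-1}\to y$. If points $x_i\in\gamma_i^{-1}S_R(\gamma_i)$ accumulated at $y$, the products $(\gamma_i^{-1}\cdot x_i)_1$ would be unbounded, which they are not. Hence these sets avoid a fixed open neighbourhood of $y$ for large $i$. Let $C$ be its complement.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:odd}]
Assume that $\Gamma$ exists, and fix $R$ as in Lemma \ref{lem:shadows}. By Lemma \ref{lem:shadows} (2) and Lemma \ref{lem:comparison}, the numbers
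\[
\epsilon_n:=\max_{|\gamma|=n}\frac{\lambda(S_R(\gamma))}{\nu(S_R(\gamma))}
\]
tend to $0$. By Lemma \ref{lem:shadows} (1),
\[
1=\lambda(\partial\Gamma)\leq\sum_{|\gamma|=n}\lambda(S_R(\gamma))\leq\epsilon_n\sum_{|\gamma|=n}\nu(S_R(\gamma))\leq\epsilon_n\,m_R\,\nu(\partial\Gamma)
\]
for all $n$. Since $\nu$ is finite, this is a contradiction.
\end{proof}

\end{document}
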